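# Images of holomorphic map germs and rational chain connectedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which set germs are images of holomorphic map germs $(\mathbb C^N,0)\to(\mathbb C^m,0)$. They are exactly the irreducible analytic germs of dimension at most $N$ whose resolutions have a rationally chain connected central fibre. In particular, every klt singularity of dimension $d$ is an image of $(\mathbb C^d,0)$. We also classify, in all dimensions, the images of algebraic map germs in the sense of Joiţa and Tibăr. As applications, we obtain a local characterisation of rationally connected manifolds and determine all fibres of projective birational morphisms onto smooth varieties.

## 1. Introduction

A holomorphic germ $F:(\mathbb C^N,0)\to(\mathbb C^m,0)$ *has image* $(Y,0)$ if the germ of $F(\Omega)$ at $0$ equals $(Y,0)$ for all sufficiently small balls $\Omega$ about $0$. The germ $(x,y)\mapsto(x,xy)$ has no image in this sense. The need to control this phenomenon goes back to Mather.

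Joiţa and Tibăr [JT2] introduced a substitute that always exists. Let $\mathcal A_{X,p}$ be the set of irreducible curve germs in $(X,p)$, together with the constant germ. The *curve image* of $F:(X,p)\to(Y,0)$ is the subset $F_*\mathcal A_{X,p}$ of $\mathcal A_{Y,0}$. For both notions, the basic problem is to decide which images occur.

### Previous results

* A germ $F:(X,p)\to(Y,0)$ of irreducible spaces maps neighbourhoods of $p$ onto neighbourhoods of $0$ if and only if $F_*\mathcal A_{X,p}=\mathcal A_{Y,0}$ [JT1, Theorem 3.5].
* An irreducible surface germ is an image of $(\mathbb C^2,0)$ if and only if the exceptional curves of a resolution are rational (Colţoiu–Joiţa [CJ]).
* When the target is a surface, curve images are described by finite "blossom trees". When it is $\mathbb C^2$, every curve image is realised with source $\mathbb C^2$ [JT2]. That paper leaves targets of dimension greater than two open.
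* Fibres of resolutions of Kawamata log terminal (klt) singularities are rationally chain connected. This is due to Hacon–McKernan [HM, Corollary 1.5], and to Fujino [Fj, Corollary 1.2] in the analytic case.

I know of no earlier characterisation of images of dimension at least three.

### New results

A projective algebraic set, possibly reducible, is *rationally chain connected* (RCC) if it is nonempty and any two of its points are joined by a chain of rational curves in it. A point is RCC. A *resolution* of an irreducible germ $(Y,0)$ is any projective bimeromorphic morphism $\tau:S\to Y$ from a manifold onto a representative. A germ is *Nash* if its components are algebraic power series.

**Theorem A.** *A set germ $(Y,0)\subset(\mathbb C^m,0)$ is the image of a holomorphic germ $(\mathbb C^N,0)\to(\mathbb C^m,0)$ if and only if*

1. *$Y$ is an irreducible analytic germ of dimension at most $N$, and*
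2. *$\tau^{-1}(0)$ is RCC for some, equivalently every, resolution $\tau$ of $Y$.*

*For an irreducible analytic germ, (2) holds if and only if any two curve germs in $Y$ belong to the curve image of a single germ $(\mathbb C^2,0)\to(Y,0)$.*

For a resolution $\tau:S\to Y$ and a nonempty closed algebraic set $B\subset\tau^{-1}(0)$, define the *blossom*
$$\mathcal B(S,B)=\bigcup_{b\in B}\tau_*\mathcal A_{S,b}.$$
In [JT2], $B$ is the union of the thick branches of the tree, or a single point.

**Theorem B.** *Let $(Y,0)$ be irreducible of dimension $d\ge1$.*

1. *If $B$ is RCC, then $\mathcal B(S,B)$ is the curve image of a germ $F:(\mathbb C^d,0)\to(Y,0)$. If $Y$ and $\tau$ are algebraic, $F$ can be chosen Nash.*
2. *If $\mathcal B(S,B)$ is the curve image of a germ $(\mathbb C^N,0)\to(Y,0)$, for any $N$, then $B$ is RCC.*
3. *If $Y$ is algebraic, the curve images of Nash germs $(\mathbb C^N,0)\to(Y,0)$ of generic rank $d$, for any fixed $N\ge d$, are exactly the blossoms with $\tau$ algebraic and $B$ RCC.*

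The rank condition in (3) can always be arranged, by taking $Y$ to be the normalisation of the Zariski closure of the image.

**Corollary 1.** *Every klt germ of dimension $d$ is an image of $(\mathbb C^d,0)$.*

**Corollary 2.** *For a connected projective manifold $V\subset\mathbb P^r$ of dimension $d$, the following are equivalent:*

* *$V$ is rationally connected;*
* *the affine cone over $V$ is, at its vertex, the image of a smooth germ;*
* *some meromorphic germ $(\mathbb C^{d+1},0)\dashrightarrow V$ takes every value of $V$ in every neighbourhood of $0$.*

Thus every rationally connected manifold is unirational in a local sense. For example, for $d\ge2$ the germ $z_0^k+\dots+z_d^k=0$ is an image of $(\mathbb C^d,0)$ exactly when $k\le d$. The recent theorem that rationally connected manifolds are Oka [ADGWX] concerns entire maps rather than germs, and is not used here.

**Corollary 3.** *A projective algebraic set is isomorphic to a reduced fibre of a projective birational morphism onto a smooth variety if and only if it is RCC.*

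The main work lies in the following existence theorem.

**Theorem C.** *Let $U\subset\mathbb C^m$ be an open neighbourhood of $0$, let $S\subset U\times\mathbb P^r$ be a closed submanifold, and let $B\subset S\cap(\{0\}\times\mathbb P^r)$ be an RCC closed algebraic set. For some $N$ there is a meromorphic germ $\varphi:(\mathbb C^N,0)\dashrightarrow S$ such that*

* *the cluster set of $\varphi$ at $0$ is $B$;*
* *the image of every neighbourhood of $0$ contains a neighbourhood of $B$ in $S$.*

*If $S$ is algebraic, $\varphi$ can be given by algebraic power series.*

### Method

We parametrise chains of rational curves in $B$ by a smooth hypersurface $W\subset\mathbb A^n$ (§3). We place these chains in a modification of $\mathbb A^n\times\mathbb A^1$, so negatively that the map to $S$ extends formally (§4). Since $W$ is affine, no obstruction comes from the parameter directions. A substitution then shrinks all of $\mathbb A^n$ to one point, and Newton's method repairs a truncation of the formal map (§5). Finally we reduce the dimension of the source (§6).

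The use of chains of negative rational curves is in the spirit of the surface case [CJ]. The Newton iteration is a variant of those of Tougeron and Elkik [El]. The last step of §5 uses a spray, as in Gromov [Gr].

## 2. Curves and cluster sets

**Lemma 2.1.** *Let $f:(X,p)\to(Y,y)$ be holomorphic. A nonconstant $C\in\mathcal A_{Y,y}$ belongs to $f_*\mathcal A_{X,p}$ if and only if $p$ is in the closure of $f^{-1}(C\setminus\{y\})$.*

This is the curve selection lemma for $f^{-1}(C)\setminus f^{-1}(y)$. It implies that curves lift along any germ that maps neighbourhoods onto neighbourhoods. By compactness, they also lift along a proper surjection, to some point of the fibre. In particular $\mathcal B(S,\tau^{-1}(0))=\mathcal A_{Y,0}$.

We write meromorphic germs into $U\times\mathbb P^r$ as $\varphi=(\Phi',[\Phi''])$. Here $\Phi'$ and $\Phi''$ are holomorphic, $\Phi'(0)=0$ and $\Phi''\not\equiv0$. Values are taken only where $\Phi''\ne0$. The *cluster set* $\operatorname{Cl}(\varphi)$ is the set of limits of $\varphi(x_j)$ with $x_j\to0$. Equivalently, it is the fibre over $0$ of the closed graph.

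**Lemma 2.2.** *The cluster set of a meromorphic germ on $(\mathbb C^N,0)$ is RCC.*

*Proof.* By Hironaka, finitely many blow-ups with smooth centres make $\varphi$ holomorphic. Then $\operatorname{Cl}(\varphi)$ is the image of the central fibre. The fibres of each blow-up are projective spaces, and every map from $\mathbb P^1$ lifts through it. So the central fibre remains RCC at each step. ∎

Let $\tau:S\to Y\subset U$ be a resolution, with $\dim Y\ge1$. After shrinking, $S$ is closed in $U\times\mathbb P^r$. There is a nowhere dense analytic set $\Sigma\ni0$ outside which $\tau$ is invertible, with inverse $z\mapsto(z,[\eta(z)])$ for a holomorphic map $\eta:Y\to\mathbb C^{r+1}$. A curve germ not contained in $\Sigma$ has a unique lift to $S$. We call the base point of the lift its *centre*, and we speak of centres only for such curves. The set of centres of the curves in $\mathcal B(S,B)$ is $B$.

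**Lemma 2.3.** *Suppose $F:(\mathbb C^N,0)\to(Y,0)$ does not map into $\Sigma$. Then the set of centres of the curves in its curve image is $\operatorname{Cl}(\tau^{-1}F)$. In particular, this set is RCC.*

*Proof.* Each centre is a cluster value. Conversely, the preimage of $\Sigma$ is nowhere dense in the closed graph of $\tau^{-1}F$. So every point of the graph over $0$ lies on a curve germ of the graph that is not contained in this preimage. Project that curve to $\mathbb C^N$. ∎

## 3. Chains parametrised by a hypersurface

**Lemma 3.1.** *For every nonempty scheme $M$ of finite type over $\mathbb C$, there are a smooth closed hypersurface $W\subset\mathbb A^n$, possibly disconnected, and a surjective morphism $W\to M$.*

*Proof.* By Noether normalisation, the primitive element theorem and Noetherian induction, $M_{\rm red}$ is a finite union of nonempty locally closed sets
$$M_i\cong\{(x_i,v)\in\mathbb A^{n_i}\times\mathbb A^1:\ p_i(x_i,v)=0,\ \theta_i(x_i)\neq0\}.$$
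Here $p_i$ is monic in $v$ and has simple roots wherever $\theta_i\ne0$. Take the groups of variables $x_i$ independent, introduce new variables $a_i$, and put
$$p(x,a,v)=\prod_i p_i(x_i,v-a_i),\qquad \theta(x,a)=\operatorname{disc}_v(p)\prod_i\theta_i(x_i).$$
The set $W^0=\{p=0,\ \theta\ne0\}$ is smooth. It is the disjoint union of the pieces on which the individual factors vanish. The $i$-th piece maps to $M_i$ by $(x,a,v)\mapsto(x_i,v-a_i)$. This map is onto: given a point of $M_i$, choose the other $x_j$ with $\theta_j(x_j)\ne0$, and then choose $a$ general.

Let $W$ be the image of $W^0$ under the automorphism $v\mapsto v+1/\theta$ of $\{\theta\ne0\}$. The roots of the monic polynomial $p$ are locally bounded in $(x,a)$. Hence the last coordinate on $W$ tends to infinity as $(x,a)$ approaches a point of $\{\theta=0\}$. So $W$ is closed in the whole affine space. ∎

Until the end of §5, let $S$ and $B$ be as in Theorem C, and fix $b_0\in B$. A *chain of length* $\ell\ge1$ is the nodal curve $\Gamma=\Gamma_1\cup\dots\cup\Gamma_\ell$, where $\Gamma_i=\mathbb P^1$ and $\infty\in\Gamma_i$ is glued to $0\in\Gamma_{i+1}$. Its ends are $c_0=0\in\Gamma_1$ and $c_\ell=\infty\in\Gamma_\ell$.

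**Lemma 3.2.** *There are a smooth hypersurface $W=\{g=0\}\subset\mathbb A^n$ with $g$ squarefree, a chain $\Gamma$, and a morphism $u:W\times\Gamma\to B$ such that $u(w,c_0)=b_0$ for all $w$, and $w\mapsto b(w):=u(w,c_\ell)$ maps $W$ onto $B$.*

*Proof.* Morphisms from chains to $B$ that send $c_0$ to $b_0$ are parametrised by countably many schemes of finite type [Ko, I.1]. Evaluation at the other end gives countably many constructible sets. They cover $B$, because $B$ is RCC.

An irreducible complex variety is not a countable union of proper closed subsets. By Noetherian induction, finitely many of these constructible sets therefore cover $B$. Add constant components so that the corresponding chains have equal length. Now apply Lemma 3.1 to the disjoint union of their parameter schemes. ∎

## 4. A formal solution

Use coordinates $(z,\zeta)$ on $U\times\mathbb C^{r+1}$. Let $K\subset U\times\mathbb C^{r+1}$ be the cone over $S$, that is, the image of the total space of $\mathcal O_S(-1)$. It is analytic, and smooth where $\zeta\ne0$. Its ideal $I\subset\mathbb C\{z,\zeta\}$ is generated by finitely many $P_i\in\mathbb C\{z\}[\zeta]$ that are homogeneous in $\zeta$. These define $S$ near $z=0$. For $b\in B$, let $L_b\subset K$ be the corresponding line in $\{0\}\times\mathbb C^{r+1}$.

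Put $A=\mathbb C[x_1,\dots,x_n][[t]]$.

**Proposition 4.1.** *There is $G=(G',G'')\in(tA)^m\times(tA)^{r+1}$ with the following properties. Here $J\subset A$ is the ideal generated by the components of $G''$.*

* (a) *$P_i(G)=0$ for all $i$.*
* (b) *$J$ contains a power of $t$.*
* (c) *$B\subset\mathbb P^r$ is the zero set of finitely many forms $Q_j$, of a common degree $\lambda\geq1$, with $Q_j(G'')\in tJ^\lambda$.*
* (d) *For $w\in W$, every coefficient of the series $G(w,t)$ lies in $L_{b(w)}$.*

*Proof.* The infinitesimal neighbourhoods $S_j$ of the central fibre of $S$, defined by the $P_i$ and $(z)^j$, are projective schemes. By a map from a scheme of finite type to $S$ we mean a morphism to some $S_j$.

Since $S$ is smooth, the Jacobian criterion gives the usual lifting property. A map $f$ extends Zariski-locally across a square-zero thickening with ideal $\mathcal N$, and the extensions form a torsor under $f^*T_S\otimes\mathcal N$. So a global extension exists if $H^1(f^*T_S\otimes\mathcal N)=0$.

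**Step 1: a toric surface.** Since $W$ is affine, Serre's theorem gives $k\ge3$ such that $u^*T_S\otimes\mathcal O_{\mathbb P^1}(a)$ is globally generated on each $W\times\Gamma_i$ for all $a\ge k-2$. Define
$$v_0=(1,0),\qquad v_1=(0,1),\qquad v_{i+1}=kv_i-v_{i-1}\quad(1\le i\le\ell).$$
The second coordinates increase, and $\det(v_i,v_{i+1})=1$. So these vectors define a regular subdivision of a strictly convex cone. Let $T$ be its smooth toric surface; see [Fu] for the toric facts used below. The boundary of $T$ is
$$\Delta=\Gamma_0+\Gamma_1+\dots+\Gamma_\ell+\Gamma_{\ell+1}.$$
We identify its compact part with $\Gamma$. The components $\Gamma_0$ and $\Gamma_{\ell+1}$ are affine lines attached at $c_0$ and $c_\ell$. For $1\le i\le \ell$ we have $\Gamma_i^2=-k$, so $-\Delta\cdot\Gamma_i=k-2$.

Extend $u$ to $W\times\Delta$ by contracting the two affine lines, and write $u_w=u(w,\cdot)$. Then
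$$u_w^*T_S\otimes\mathcal O_\Delta(-j\Delta)\ \text{ is globally generated for all } w\in W,\ j\ge1.\tag{1}$$
Indeed, this holds on each component, and a section can be extended along the chain one component at a time.

Let $T'$ be the toric surface of the same fan for the sublattice $\mathbb Zv_0\oplus\mathbb Zv_{\ell+1}$. There are a finite morphism $T'\to T$ and a projective birational morphism $T'\to\mathbb A^2$. The latter is an isomorphism outside the origin. Choose the toric coordinates $(t,v)$ of $\mathbb A^2$ so that $\{t=0\}$ corresponds to $\Gamma_0$ and $\{v=0\}$ to $\Gamma_{\ell+1}$.

Pull back along the flat morphism $(x,t)\mapsto(t,g(x))$ to obtain
$$X=\mathbb A^{n+1}\times_{\mathbb A^2}T',\qquad \pi:X\to\mathbb A^{n+1},\qquad q:X\to T.$$
The projective morphism $\pi$ is an isomorphism outside $W\times\{0\}$, and its fibres have dimension at most one. Together with toric vanishing and flat base change, this gives
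$$H^0(X,\mathcal O_X)=\mathbb C[x,t],\qquad H^1(X,\mathcal O_X)=0,\qquad H^2(X,\mathcal F)=0$$
for every coherent sheaf $\mathcal F$. Consequently,
$$H^1(X,\mathcal F)=0\ \text{ for every globally generated coherent sheaf }\mathcal F.\tag{2}$$

**Step 2: a map on a divisor.** Consider the effective Cartier divisors
$$D=q^*\Delta,\qquad D_0=q^*\Gamma_0,\qquad D_1=D-D_0.$$
The support of $D$ is $\{tg=0\}$, and that of $D_1$ is $\{g=0\}$. We have $\mathcal O(-D_0)\cap\mathcal O(-D_1)=\mathcal O(-D)$. This holds on the normal surface $T'$, where the two divisors have no common component, and it is preserved by flat pullback.

Choose $a$ such that $g^a$ vanishes on the scheme $D_1$, and put $D'=D\cap\{g^a=0\}$. Then $D_1\subset D'\subset D$, so $D$ is the scheme-theoretic union of $D_0$ and $D'$.

Since $W$ is smooth and affine, there is a retraction $\rho:\operatorname{Spec}\mathbb C[x]/(g^a)\to W$. Define
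$$f_1=b_0\ \text{ on }D_0,\qquad f_1=u(\rho(x),q)\ \text{ on }D'.$$
These agree on the scheme $D_0\cap D'$, because $q$ maps $D_0$ into $\Gamma_0$ and $u$ is constant on $W\times\Gamma_0$. They therefore glue to a morphism $f_1:D\to B$.

**Step 3: extension to all orders.** For $j\ge1$ put $\mathcal E=f_1^*T_S\otimes\mathcal O_D(-jD)$. We claim that $H^1(D,\mathcal E)=0$.

This group is a finite $\mathbb C[x,t]$-module supported in $W\times\{0\}$. Let $\mathfrak n$ be the maximal ideal of a point $(w,0)$ with $w\in W$. The scheme-theoretic fibre of $D$ over this point lies in $D'$, and $f_1=u_w\circ q$ on it. Hence $\mathcal E/\mathfrak n\mathcal E$ is a pullback of the bundle in (1), and is globally generated.

Each $\mathfrak n^i\mathcal E/\mathfrak n^{i+1}\mathcal E$ is a quotient of a sum of copies of $\mathcal E/\mathfrak n\mathcal E$. By (2), it has no $H^1$. Thus $H^1(\mathcal E/\mathfrak n^i\mathcal E)=0$ for all $i$, and the theorem on formal functions proves the claim.

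It follows that $f_1$ extends successively to compatible maps $f_j:jD\to S$.

**Step 4: homogeneous coordinates.** Each subscheme $X_i=\{t^i=0\}$ of $X$ lies in some $jD$. So we have compatible maps $X_i\to S$. Put $X_A=X\times_{\mathbb A^{n+1}}\operatorname{Spec}A$. This scheme is projective over the $t$-adically complete Noetherian ring $A$.

By Grothendieck's algebraisation of morphisms [EGA, 5.4.1], the maps $X_i\to\mathbb P^r$ come from an $A$-morphism $f:X_A\to\mathbb P^r_A$. By formal functions and flat base change,
$$\varprojlim H^0(X_i,\mathcal O)=H^0(X_A,\mathcal O)=A.$$
So the coordinates $z$ give an element $G'\in A^m$. It vanishes at every point with $t=0$, hence $G'\in(tA)^m$.

The ring $A$ is regular and $\operatorname{Pic}A=\operatorname{Pic}\mathbb C[x]=0$, so $\operatorname{Pic}A[1/t]=0$. Over $A[1/t]$ the morphism $\pi$ is an isomorphism. There $f$ is therefore given by a vector $G''$ whose components generate the unit ideal. After multiplication by a power of $t$, we have $G''\in(tA)^{r+1}$. This proves (b).

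The form $P_i(G',\zeta)$ pulls back under $f$ to a section of a line bundle. This section vanishes modulo every power of $t$, so it is zero by formal functions. This proves (a).

The scheme $\operatorname{Proj}\bigoplus J^i\subset\mathbb P^r_A$ is the closure of the graph of $[G'']$ over $A[1/t]$. It is therefore contained in the closed set $f(X_A)$. Its part over $t=0$ thus lies in $\mathbb A^n\times B$ as a set. Hence every form of positive degree vanishing on $B$ is nilpotent in $\bigoplus J^i/tJ^i$. Suitable powers of defining equations of $B$ now satisfy (c).

Finally, let $w\in W$. The line $\{w\}\times\mathbb A^1$ lifts to $X$ along the strict transform of $\{v=0\}$. This lift lies in $D'$, and $q$ maps it into $\Gamma_{\ell+1}$. So every $f_j$ is constant on it, with value $b(w)$. Thus $G'(w,t)=0$ and $[G''(w,t)]=b(w)$, which proves (d). ∎

## 5. Proof of Theorem C

**Lemma 5.1.** *There are $h\ge1$ and germs of holomorphic vector fields $\chi_0,\dots,\chi_r$ on $(\mathbb C^{m+r+1},0)$, with coefficients in $I$, such that*
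$$\chi_i(P)\equiv\zeta_i^hP\pmod{I^2}\qquad\text{for all }P\in I.$$

*Proof.* Let $\mathcal I$ be the ideal sheaf of $K$. At smooth points of $K$, the map $d:\mathcal I/\mathcal I^2\to\Omega^1_{\mathbb C^{m+r+1}}|_K$ is split injective. Hence the coherent cokernel of
$$\mathcal Hom(\Omega^1_{\mathbb C^{m+r+1}}|_K,\mathcal I/\mathcal I^2)\longrightarrow\mathcal End(\mathcal I/\mathcal I^2),\qquad \psi\mapsto\psi\circ d,$$
is supported in $\{\zeta=0\}$. By the Nullstellensatz, there are $h$ and germs $\psi_i$ at the origin with $\psi_i\circ d=\zeta_i^h\cdot\mathrm{id}$. Lift $\psi_i$ to a homomorphism from the free module of $1$-forms to $I$. This is $\chi_i$. ∎

**Step 1: shrinking $\mathbb A^n$ to a point.** Proposition 4.1 gives an integer $c\ge1$ and finitely many identities
$$P_i(G)=0,\qquad \sum_i\beta_i\,(G''_i)^h=t^c,\qquad Q_j(G'')=\sum_{|\alpha|=\lambda}R_{j\alpha}\,(G'')^\alpha,\tag{3}$$
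with $\beta_i,R_{j\alpha}\in tA$. Fix $\nu>c(\lambda+1)$. In particular, $\nu>2c$.

Let $G^0,\beta_i^0,R^0_{j\alpha}$ be the truncations modulo $t^{\nu+1}$. Their components lie in $t\,\mathbb C[x,t]$. Let $\delta$ bound their degrees in $x$. When the truncations are substituted in (3), each error has the form
$$\sum_{i>\nu}p_i(x)t^i,\qquad \deg p_i\le\delta i.\tag{4}$$
The degree bound holds because every truncation is divisible by $t$.

Choose $\kappa>\delta(\nu+1)$ and substitute
$$x=y/s,\qquad t=s^\kappa.$$
From now on $t$ stands for $s^\kappa$, and we put $\mathcal O=\mathbb C\{y,s\}$. The truncations become elements of $s\,\mathbb C[y,s]$. The $i$-th term of (4) becomes a polynomial divisible by $s^{(\kappa-\delta)i}$, and $(\kappa-\delta)(\nu+1)>\kappa\nu$. So the truncations satisfy (3) modulo $t^\nu$ in $\mathbb C[[y,s]]$, and hence in $\mathcal O$.

We record a consequence. Let $\Phi=(\Phi',\Phi'')$ be any holomorphic germ in $y,s$ and possibly further variables, with $\Phi\equiv G^0\pmod{t^{\nu-c}}$. Write $(\Phi'')$ for the ideal generated by the components of $\Phi''$. Then
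$$t^c\in\big((\Phi_0'')^h,\dots,(\Phi_r'')^h\big),\qquad Q_j(\Phi'')\in s\,(\Phi'')^\lambda.\tag{5}$$
For the first assertion, note that $\sum\beta_i^0(\Phi_i'')^h$ is $t^c$ times a unit, since $\nu-c>c$. For the second, the $R^0_{j\alpha}$ are divisible by $s$, and the error is a multiple of $t^{\nu-c}$, hence of $t\cdot(t^c)^\lambda$.

Put $\tilde g(y,s)=s^{\deg g}g(y/s)$. In $\mathcal O$, it is squarefree and prime to $s$. If $\tilde g(y,s)=0$ and $s\neq0$, then $y/s\in W$, and Proposition 4.1(d) gives
$$G^0(y,s)\in L_{b(y/s)}\subset K.\tag{6}$$
So $\tilde g$ divides each $P_i(G^0)$. Therefore $P_i(G^0)\in t^\nu\tilde g\,\mathcal O$.

**Step 2: Newton's method.** Suppose that $\Phi\in\mathcal O^{m+r+1}$ satisfies $\Phi\equiv G^0\pmod{t^{\nu-c}}$. Suppose also that $P(\Phi)\in t^\mu\tilde g\,\mathcal O$ for all $P\in I$, where $\mu\ge\nu$. By (5), we can write $t^c=\sum\gamma_i(\Phi_i'')^h$. Set
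$$\varepsilon=t^{-c}\sum_i\gamma_i\,\chi_i(\Phi),$$
where $\chi_i(\Phi)$ is the vector of coefficients of $\chi_i$ evaluated at $\Phi$. The components of $\varepsilon$ lie in $t^{\mu-c}\tilde g\,\mathcal O$. For $P\in I$, Taylor's formula and Lemma 5.1 give
$$P(\Phi-\varepsilon)\equiv P(\Phi)-t^{-c}\sum_i\gamma_i(\Phi_i'')^hP(\Phi)=0\pmod{t^{2\mu-2c}\tilde g}.$$

Since $2\mu-2c>\mu$, we can iterate, starting from $G^0$. The iteration converges formally to a solution of
$$P_i\big(G^0+t^{\nu-c}\tilde g\,E\big)=0\quad\text{for all }i,\qquad E\in\mathbb C[[y,s]]^{m+r+1}.$$
By Artin's theorem [A1], a system of analytic equations with a formal solution has a convergent one. We obtain a holomorphic germ
$$G^1:(\mathbb C^{n+1},0)\to(K,0),\qquad G^1\equiv G^0\pmod{t^{\nu-c}\tilde g}.$$

**Step 3: making the map submersive.** Let $\xi_1,\dots,\xi_p$ generate, near $0$, the coherent sheaf of vector fields that preserve $\mathcal I$. Their flows preserve $K$. They span the tangent space of $K$ at all smooth points near $0$. Define
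$$\Phi(y,s,a)=\exp\Big(t^\nu\sum_i a_i\xi_i\Big)\big(G^1(y,s)\big),\qquad a\in(\mathbb C^p,0),$$
where $\exp$ denotes the time-one flow. This holomorphic germ takes values in $K$ and has the form
$$\Phi=G^1+t^\nu\sum_i a_i\,\xi_i(G^1)+t^{2\nu}\sum_{i,j}a_ia_jE_{ij},\tag{7}$$
with $E_{ij}$ holomorphic. Put $\varphi=(\Phi',[\Phi''])$.

By (5), $\Phi''\ne0$ wherever $s\ne0$. So $\varphi$ is a meromorphic germ into $S$. Also by (5),
$$|Q_j(\Phi'')|\le\text{const}\cdot|s|\,\|\Phi''\|^\lambda.$$
Hence $\operatorname{Cl}(\varphi)\subset B$.

Now fix $w\in W$, and consider the points $(y,s,a)=(sw,s,0)$ with $s\ne0$ small. They tend to the origin, and $\tilde g$ vanishes at them. There $\Phi=G^1=G^0$, so $\varphi=b(w)$ by (6). By (7), the derivatives $\partial\Phi/\partial a_i=t^\nu\xi_i(\Phi)$ span the tangent space of $K$ at these points. So $\varphi$ is a submersion there.

Thus the image of every neighbourhood of $0$ contains a neighbourhood of $b(w)$. Since $w\mapsto b(w)$ is onto $B$, both assertions of Theorem C follow.

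**The algebraic case.** If $S$ is algebraic, choose the $P_i$ and $\xi_i$ polynomial. A system of polynomial equations over the ring of algebraic power series that has a formal solution also has an algebraic one [A2]. Apply this first to $E$. Then apply it to the $E_{ij}$, regarded as unknowns in the equations $P_i(\Phi)=0$ with $\Phi$ given by (7). The argument in Step 3 used only these equations and the form (7). ∎

## 6. Reducing the dimension of the source

**Proposition 6.1.** *Let $F:(\mathbb C^N,0)\to(Y,0)$ be holomorphic, with $d=\dim Y<N$. There is an algebraic hypersurface $H\ni0$, smooth at $0$, such that $F$ and $F|_H$ have the same curve image.*

*Proof.* Fix a representative $F:\Omega\to Y$ and put $k=d+1$. Let
$$Z=\{(x_1,\dots,x_k)\in\Omega^k: F(x_1)=\dots=F(x_k)\}.$$
For $1\le e\le N$, let $Z_e$ be the union of the irreducible components of $Z$ of dimension at most $d+ke$. It is closed. It contains every tuple of $Z$ for which the fibre of $F$ has dimension at most $e$ at each $x_i$. Let $Z_e^\circ\subset Z_e$ be the open part where the $x_i$ are distinct and nonzero.

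Let $\mathcal P$ be the space of polynomials of degree at most $k$ that vanish at $0$. Any $k$ distinct nonzero points impose independent conditions on $\mathcal P$. So the incidence set
$$\{(x_1,\dots,x_k,h)\in Z_e^\circ\times\mathcal P: h(x_1)=\dots=h(x_k)=0\}$$
has dimension at most $d+ke+\dim\mathcal P-k=\dim\mathcal P+ke-1$. By Sard's theorem, for almost every $h$ the hypersurface $H=\{h=0\}$ is smooth at $0$ and satisfies
$$\dim(Z_e^\circ\cap H^k)<ke\qquad(1\le e\le N).\tag{8}$$
Fix such an $H$.

Let $\gamma(t)$ be an injective parametrisation of a nonconstant curve in the curve image of $F$. Let $V$ be the closure of
$$\{(x,t):t\ne0,\ F(x)=\gamma(t)\}.$$
It is analytic and contains $(0,0)$. Write $\dim_{(0,0)}V=e+1$. Near $(0,0)$, the function $t$ is nonconstant on every branch of $V$. So at nearby points $(x,t)\in V$ with $t\ne0$, the fibre of $F$ has dimension at most $e$ at $x$. Since $N>d$, this forces $e\ge1$.

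Let $V'$ be a small representative of a component of $(V,(0,0))$ of dimension $e+1$. Regard $L=V'\cap\{t=0\}$ as a subset of $\Omega$. It has pure dimension $e$.

The function $t$ is open on $V'$. Hence every $k$-tuple of points of $L$ is a limit of $k$-tuples that lie in a common fibre $t=t_j\ne0$. Those tuples belong to $Z_e$, so $L^k\subset Z_e$. By (8), $H$ contains no component of $L$. Therefore
$$\dim(L\cap H)<e\le\dim_{(0,0)}\big(V'\cap(H\times\mathbb C)\big).$$
So $(0,0)$ is a limit of points of $V'\cap(H\times\mathbb C)$ with $t\ne0$. By Lemma 2.1, the curve belongs to the curve image of $F|_H$. ∎

## 7. Proofs of the main results

**Proof of Theorem B.** (1) Take $\varphi=(\Phi',[\Phi''])$ from Theorem C, and put $F=\Phi'=\tau\circ\varphi$. Every curve germ in $(\mathbb C^N,0)$ lifts to the closed graph of $\varphi$, whose central fibre is $B$. So the curve image of $F$ is contained in $\mathcal B(S,B)$.

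Conversely, let $C\in\mathcal A_{S,b}$ with $b\in B$ and $\tau(C)$ nonconstant. The image under $\varphi$ of every neighbourhood of $0$ contains the germ $C$. By Lemma 2.1, $\tau(C)$ is in the curve image of $F$.

Since $F$ has generic rank $d$, we have $N\ge d$. Repeated use of Proposition 6.1 reduces the source to dimension $d$. A smooth algebraic hypersurface has a Nash parametrisation, so this reduction preserves the Nash property.

(2) Such a germ does not map into $\Sigma$, and the set of centres of its curve image is $B$. Apply Lemma 2.3.

(3) By (1), each blossom in question is the curve image of a Nash germ on $\mathbb C^d$, and hence, after composing with a projection, on $\mathbb C^N$. This germ has Zariski dense image. Being Nash, it has generic rank $d$.

Conversely, a Nash germ of generic rank $d$ is the germ of a dominant morphism $F:X\to Y$, where $(X,p)$ is an irreducible affine étale neighbourhood of $0\in\mathbb A^N$. By the flattening theorem [RG, 5.2.2], the strict transform of $F$ becomes flat after a blow-up of $Y$. Resolving that blow-up gives an algebraic resolution $\tau:S\to Y$ for which the closed graph $X'\subset X\times S$ of $\tau^{-1}F$ is flat over $S$.

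Let $B$ be the fibre of $X'$ over $p$. Flat maps are open in the classical topology, so every curve germ at $b\in B$ lifts to $(X',(p,b))$. The map $X'\to X$ is proper and surjective, so every curve germ at $p$ lifts to $X'$. Hence $F_*\mathcal A_{X,p}=\mathcal B(S,B)$. By (2), $B$ is RCC. ∎

**Proof of Theorem A.** The case where $Y$ is a point is trivial, so we exclude it.

Suppose $F$ has image $Y$. Choose small balls $\Omega'\Subset\Omega$ and an open neighbourhood $V$ of $0\in\mathbb C^m$ with $F(\Omega)\cap V=F(\Omega')\cap V$. For compact $E\subset V$, the set $F(\Omega)\cap E$ is then the image of the compact set $\overline{\Omega'}\cap F^{-1}(E)$. This says that $F:\Omega\cap F^{-1}(V)\to V$ is semi-proper. By Kuhlmann's theorem [Ku], the image of a semi-proper holomorphic map is analytic. So $Y$ is analytic, of dimension at most $N$.

A small ball maps into a single irreducible component of $Y$, so $Y$ is irreducible. By Lemma 2.1, the curve image of $F$ is $\mathcal A_{Y,0}=\mathcal B(S,\tau^{-1}(0))$ for every resolution. Theorem B(2) shows that $\tau^{-1}(0)$ is RCC.

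Conversely, suppose that $Y$ is irreducible of dimension $d\le N$, and that $\tau^{-1}(0)$ is RCC for one resolution. Theorem B(1) gives $F:(\mathbb C^d,0)\to(Y,0)$ with curve image $\mathcal A_{Y,0}$. By [JT1, Theorem 3.5], stated in §1, $F$ has image $Y$. Compose it with a linear projection $\mathbb C^N\to\mathbb C^d$.

It remains to prove the two-curve criterion. If (2) holds, any two curve germs in $Y$ are the images under $F$ of arcs $\alpha_1,\alpha_2$ in $(\mathbb C^d,0)$. Both belong to the curve image of $(s,t)\mapsto F(\alpha_1(s)+\alpha_2(t))$.

Conversely, let $b_1,b_2\in\tau^{-1}(0)$, and choose curves with these centres. Apply Lemma 2.3 to a germ on $(\mathbb C^2,0)$ whose curve image contains both. It gives an RCC subset of $\tau^{-1}(0)$ containing $b_1$ and $b_2$. ∎

**Proof of Corollary 1.** Combine Theorem A with the theorem of Hacon–McKernan and Fujino stated in §1. ∎

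**Proof of Corollary 2.** The total space of $\mathcal O_V(-1)$ resolves the cone, with central fibre $V$. A projective manifold is RCC if and only if it is rationally connected [Ko, IV.3.10]. So Theorem A gives the equivalence of the first two conditions, with a germ $F$ defined on $\mathbb C^{d+1}$. Its projectivisation $[F]$ satisfies the third condition. The third implies the first by Lemma 2.2. ∎

**Proof of Corollary 3.** Necessity follows from Lemma 2.2, applied to the inverse of the morphism.

For sufficiency, let $B\subset\mathbb P^{d-1}$ be RCC. Apply Theorem B(1) to the blow-up of $\mathbb C^d$ at the origin. The resulting Nash germ is a morphism $F$ on an irreducible étale neighbourhood $(X,p)$ of $0\in\mathbb A^d$. The closed graph of $[F]:X\dashrightarrow\mathbb P^{d-1}$ is projective and birational over $X$. By Lemma 2.3, its reduced fibre over $p$ is $B$. ∎

## 8. Two differences from the surface case

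The two main theorems of [JT2] do not extend verbatim to dimension three.

**Singular sources give more curve images.** Let $Q$ be the equation of a smooth plane cubic $B$, and let $R$ range over all ternary cubic forms. Put
$$X=\{(v,\mu,R): v\in\mathbb C^3,\ \mu\in\mathbb C,\ (Q+R)(v)=0\},\qquad F(v,\mu,R)=\mu v.$$
The germ $(X,0)$ is irreducible, because the initial form $Q(v)$ of its equation is irreducible.

Every nonconstant curve in the curve image of $F$ has its tangent direction in $B$. Conversely, parametrise a curve with tangent direction in $B$ as $t^k\omega(t)$, where $k\ge2$ and $\omega(0)\neq0$. Choose a linear form $l$ with $l(\omega(0))\ne0$. Then
$$v=t\,\omega(t),\qquad \mu=t^{k-1},\qquad R=-\frac{Q(\omega(t))}{l(\omega(t))^3}\,l^3$$
is a lift to $(X,0)$. So the curve image is $\mathcal B(\mathrm{Bl}_0\mathbb C^3,B)$. By Theorem B(2), no germ with smooth source has this curve image.

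**Transcendental germs need not give blossoms.** Consider the following variant of Osgood's example, of generic rank three:
$$F(a,b,c)=\big(a,\ ab,\ a(e^b-1)+a^2c\big).$$
For $\epsilon=0,1$, put $\gamma_\epsilon(t)=t^{n+1}(1,\,t,\,e^t-1+\epsilon t^n)$. For $t\ne0$, the only preimage of $\gamma_\epsilon(t)$ is $(t^{n+1},t,\epsilon/t)$. So $\gamma_0$ belongs to the curve image and $\gamma_1$ does not.

Let $f$ be a nonzero convergent series with initial form $f_k$ of degree $k$. Then
$$f(\gamma_\epsilon(t))=t^{k(n+1)}\big(f_k(1,t,e^t-1)+O(t^n)\big).$$
Since $e^t$ is transcendental, $f_k(1,t,e^t-1)\not\equiv0$. For large $n$, the series $f(\gamma_0)$ and $f(\gamma_1)$ therefore have the same nonzero leading term.

Given any resolution of $(\mathbb C^3,0)$, apply this to the nonzero components of $\eta$ and to a nonzero function vanishing on $\Sigma$. It follows that $\gamma_0$ and $\gamma_1$ have the same centre for large $n$. Hence the curve image of $F$ is not a blossom.

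The Nash hypothesis in Theorem B(3) is therefore necessary. Theorem A and Theorem B(1)–(2) hold for all holomorphic germs, but we do not classify the transcendental curve images that are not blossoms.

## References

* [A1] M. Artin, *On the solutions of analytic equations*, Invent. Math. 5 (1968).
* [A2] M. Artin, *Algebraic approximation of structures over complete local rings*, Publ. Math. IHÉS 36 (1969).
* [ADGWX] S. An, Y.-H. Du, B. Guo, P.-C. Wang, S.-Y. Xie, *A local approximation characterization of Oka manifolds*, arXiv:2610.10475.
* [CJ] M. Colţoiu, C. Joiţa, *On the parametrization of germs of two-dimensional singularities*, J. Geom. Anal. 25 (2015).
* [EGA] A. Grothendieck, *Éléments de géométrie algébrique III, première partie*, Publ. Math. IHÉS 11 (1961).
* [El] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. École Norm. Sup. 6 (1973).
* [Fj] O. Fujino, *Rational chain connectedness in the complex analytic setting*, arXiv:2602.19415.
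* [Fu] W. Fulton, *Introduction to Toric Varieties*, Princeton University Press, 1993.
* [Gr] M. Gromov, *Oka's principle for holomorphic sections of elliptic bundles*, J. Amer. Math. Soc. 2 (1989).
* [HM] C. Hacon, J. McKernan, *On Shokurov's rational connectedness conjecture*, Duke Math. J. 138 (2007).
* [JT1] C. Joiţa, M. Tibăr, *The local image problem for complex analytic maps*, Ark. Mat. 59 (2021), 345–358.
* [JT2] C. Joiţa, M. Tibăr, *The image complexity of an analytic map germ*, arXiv:2403.09844.
* [Ko] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.
* [Ku] N. Kuhlmann, *Über holomorphe Abbildungen komplexer Räume*, Arch. Math. 15 (1964).
* [RG] M. Raynaud, L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).
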